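\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A polynomial bound for bimodule projections]{A polynomial bound for
bimodule projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal masa bimodule idempotent of norm at most $\gamma$
lies in the Boolean algebra generated by $\gamma^{6+o(1)}$ contractive ones.
The best previous bound was $2^{O(\gamma^4)}$, and $\lfloor\gamma^2\rfloor$
generators may be needed. More precisely, the symbol of the idempotent is
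uniformly within $\eps$ of a linear combination of
$(\gamma^3/\eps)^{2+o(1)}$ symbols of contractive idempotents. It follows
that the idempotent is given exactly by a Boolean formula of polynomial
length in contractive idempotents.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cl D$ be a masa acting on a separable Hilbert space $\cl H$. By a
{\bf bimodule projection} we mean an idempotent w*-continuous
$\cl D$-bimodule map $P:B(\cl H)\to B(\cl H)$. These maps commute, and they
form a Boolean algebra in which the meet is composition and the complement
of $P$ is $\mathrm{id}-P$.

Katavolos and Paulsen \cite{kp}, extending results of Livshits \cite{liv}
and Solel \cite{sol}, proved that if $\|P\|<2/\sqrt3$, then $P$ is
contractive and its range is a sum of full corners. They asked whether, in
the discrete case, the contractive bimodule projections generate the whole
Boolean algebra. Following progress in \cite{bht} and \cite{gh}, this was
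proved by Beke, Goh, Hatami, Jaffe and Naylor \cite{bghjn}, for discrete and
continuous masas alike. They show that if $\|P\|\le\gamma$, then $P$ is a
signed sum of at most $2^{C\gamma^4}$ contractive projections. (Their
original exponent was $\gamma^6$; they credit the first proof with
$\gamma^4$ to Carenini.) To our knowledge, no smaller bound has appeared for
the number of contractive projections needed to generate $P$.

We show that this number is polynomial in the norm. For every $\delta>0$,
a bimodule projection of norm at most $\gamma$ lies in the Boolean algebra
generated by at most
\[
C_\delta\,\gamma^{6+\delta}
\]
contractive ones (Theorem \ref{main}). We deduce this from a stronger
statement, valid for all integer valued Schur multipliers: the symbol is
uniformly within $\eps$ of a linear combination of at most
$C_\delta(\gamma^3/\eps)^{2+\delta}$ symbols of contractive projections. For
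an $n\times n$ matrix, Grothendieck's inequality and random sampling give
such an approximation with $O(\gamma^2\eps^{-2}\log n)$ terms. The point is
to remove the dependence on $n$, which is impossible for general real
matrices. In the language of communication complexity (see \cite{hhh}), a
Boolean matrix of factorization norm $\gamma$ is computed by
$\gamma^{6+o(1)}$ non-adaptive equality queries.

We begin by splitting an integer matrix into pieces which, after repeated
rows and columns are removed, have boundedly many non-zero entries in each
row and column. The idea of splitting off an average of rows, so that the
sum of the squared norms does not increase, is taken from \cite{gh} and
\cite{bghjn}, and has its origin in the work of Green and Sanders \cite{gs}.
In those papers the averages are only almost integer valued, and the errors
grow at each step. We work instead in a Hilbert space that is also an
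algebra, where a suitable average can be corrected to an integer valued
function at a small cost in norm. Thus the pieces are exactly sparse and
still have small multiplier norm.

In the third section we show that a matrix with these two properties is
close to a combination of small rectangles, and we sample from this
combination using the local lemma. The fourth section treats the discrete
case, and the fifth passes to arbitrary masas by means of the symbol
calculus of \cite{kp}. We do not use the theorem of \cite{bghjn}.

In the final section we show that the exponent $6$ cannot be replaced by any
number less than $2$. We do not determine the optimal exponent, nor do we
improve the bound of \cite{bghjn} for exact signed sums.

\section{Splitting Integer Matrices}

All matrices are real, and in this section and the next they are finite.
Logarithms are natural unless a base is shown, and $C$ denotes an absolute
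constant whose value may change. For a matrix $A$ on $X\times Y$ we write
$\|A\|_\infty$ for the supremum of the moduli of its entries and $\|A\|_m$
for its norm as a Schur multiplier. Recall (see \cite{pa}) that
$\|A\|_m\le\gamma$ if and only if $A(x,y)=\langle u_x,v_y\rangle$ for
vectors in a Hilbert space, which may be taken real, with $\|u_x\|\le\gamma$
and $\|v_y\|\le1$. In particular $\|A\|_\infty\le\|A\|_m$.

\begin{defn}
A matrix is {\bf blocky} if it is the characteristic function of a set
$\bigcup_t I_t\times J_t$, where the sets $I_t$ are pairwise disjoint and so
are the sets $J_t$. A matrix has {\bf degree} at most $D$ if each row and
each column has at most $D$ non-zero entries. An {\bf inflation} of $G$ is a
matrix obtained from $G$ by repeating rows and columns.
\end{defn}

By \cite{liv} and \cite[Section 2]{kp}, the blocky matrices are the
contractive idempotent Schur multipliers, and they are also the 0--1
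matrices in which no $2\times2$ submatrix contains exactly three 1's.
Inflation preserves both blockiness and the multiplier norm.

\begin{lemma}\label{algebra}
Let $A$ be a matrix on $X\times Y$ with $\|A\|_m\le\gamma$ and with at most
$N$ non-zero entries in each row, where $N\ge1$. Then there is a subalgebra
$\cl A$ of $\bb R^Y$, not necessarily unital, with an inner product such
that:
\begin{enumerate}
\item[(i)] $\max_y|f(y)|\le\|f\|$ and $\sum_y f(y)^2\le N\|f\|^2$ for all
$f\in\cl A$,
\item[(ii)] multiplication is a contraction from the Hilbert space tensor
product $\cl A\otimes\cl A$ to $\cl A$,
\item[(iii)] every row of $A$ lies in $\cl A$ and has norm at most $3\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A(x,y)=\langle u_x,v_y\rangle$ as above, with vectors in a real
Hilbert space $F_1$. Put $\xi_1(y)=v_y/2$, and for $n\ge2$ define
\[
F_n=\bigoplus_{i+j=n}F_i\otimes F_j,\qquad
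\xi_n(y)=\bigoplus_{i+j=n}\xi_i(y)\otimes\xi_j(y).
\]
The sums $s_n=\sum_{k\le n}\|\xi_k(y)\|^2$ satisfy $s_1\le1/4$ and
$s_{n+1}\le1/4+s_n^2$, so they are at most $1/2$. Hence
$\xi(y)=\bigoplus_n\xi_n(y)$ is in the unit ball of $F=\bigoplus_nF_n$, and
\[
F=F_1\oplus(F\otimes F),\qquad
\xi(y)=\tfrac12v_y\oplus\bigl(\xi(y)\otimes\xi(y)\bigr).
\]
Let $\cl A$ consist of the functions
$\hat\zeta(y)=\langle\zeta,\xi(y)\rangle$, $\zeta\in F$, and let
$\|\cdot\|_0$ be the quotient norm. Then $|f(y)|\le\|f\|_0$, and the row $x$
is represented by $2u_x\oplus0$. The function
$\sum_i\hat\zeta_i\hat\zeta_i'$ is represented by
$0\oplus\sum_i\zeta_i\otimes\zeta_i'$. Taking representatives of least norm,
we see that $\cl A$ is an algebra and that (ii) holds for $\|\cdot\|_0$.

Now set $\|f\|^2=\|f\|_0^2+N^{-1}\|f\|_2^2$, where $\|\cdot\|_2$ is the norm
of $\ell^2(Y)$. Then (i) holds, and each row has squared norm at most
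$4\gamma^2+\gamma^2$. For $f_i,g_i\in\cl A$ we have
\[
\Bigl\|\sum_if_ig_i\Bigr\|_2^2\le\sum_y\Bigl\|\sum_if_i(y)g_i\Bigr\|_0^2
=\sum_{i,j}\langle f_i,f_j\rangle_2\langle g_i,g_j\rangle_0 .
\]
Therefore
\[
\Bigl\|\sum_if_ig_i\Bigr\|^2\le
\sum_{i,j}\langle f_i,f_j\rangle\langle g_i,g_j\rangle_0
\le\Bigl\|\sum_if_i\otimes g_i\Bigr\|^2,
\]
which is (ii).
\end{proof}

Fix such an algebra and let $\Lambda=\cl A\cap\bb Z^Y$. Every non-zero
element of $\Lambda$ has norm at least $1$. Property (ii) passes to the
complexification of $\cl A$, which is thus a Banach algebra, and by
iteration it holds for products of any number of factors. The next lemma is
the exact correction mentioned in the introduction.

\begin{lemma}\label{round}
Let $r\ge1$ and $0<\sigma\le10^{-3}$. Let $u$ be a random element of
$\Lambda$ with $\|u\|\le r$, and put $c=\bb Eu$, $p=u-c$ and
$\rho=(\bb E\|p\|^2)^{1/2}$. Suppose that
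\begin{equation}\label{subg}
\bb E\exp\langle p,f\rangle\le\exp\bigl(\sigma^2\|f\|^2/4r^2\bigr)
\qquad(f\in\cl A).
\end{equation}
Then there is $z\in\Lambda$ with $\|z-c\|\le10\sigma\rho/r\le1/100$.
\end{lemma}

\begin{proof}
Note that $\rho\le r$ and $\|p\|\le2r$. If $\|f\|=2r/\sigma$, then
\eqref{subg} gives $\bb E\exp|\langle p,f\rangle|\le2e<6$. By homogeneity,
\[
\bb E|\langle p,f\rangle|^k\le6\,k!\,(\sigma\|f\|/2r)^k\qquad(f\in\cl A).
\]
Let $p'$ be an independent copy of $p$. For $k\ge2$ we have
$\bb E\|p'\|^k\le(2r)^{k-2}\rho^2$, and so by Lemma \ref{algebra}(ii),
\[
\|\bb E\,p^k\|^2\le\|\bb E\,p^{\otimes k}\|^2=\bb E\langle p,p'\rangle^k
\le6\,k!\,\sigma^k(\rho/2r)^2 .
\]
Since $\bb Ep=0$, the function $h=\bb Ee^{2\pi ip}-1$ equals
$\sum_{k\ge2}(2\pi i)^k\,\bb Ep^k/k!$. With $\omega=2\pi\sqrt\sigma<1/5$ we
obtain
\[
\|h\|\le\frac{\sqrt6\,\rho}{2r}\sum_{k\ge2}\frac{\omega^k}{\sqrt{k!}}
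\le\frac{\sqrt3\,\rho}{2r}\cdot\frac{\omega^2}{1-\omega}
\le\frac{50\sigma\rho}{r}\le\frac1{20}.
\]
Hence the power series for $g=(2\pi i)^{-1}\log(1+h)$ converges in the
complexification of $\cl A$, and $\|g\|\le10\sigma\rho/r$. Because $u$ is
integer valued, $e^{2\pi ip}=e^{-2\pi ic}$ for every value of $u$. Thus
$e^{2\pi ig}=1+h=e^{-2\pi ic}$, so $z=c+g$ is integer valued and lies in
$\Lambda$.
\end{proof}

\begin{lemma}\label{split}
Let $r$ and $\sigma$ be as above, and put $q=1/(1-100\sigma)$. Let
$\Omega\subseteq\Lambda$ be a set of at least $2\exp(4r^4/\sigma^2)$
functions of norm at most $r$, all positive at one point $y_0$. Then some
$u\in\Omega$ is the sum of two non-zero elements $z,z'$ of $\Lambda$ with
$\|z\|^{2q}+\|z'\|^{2q}\le\|u\|^{2q}$.
\end{lemma}

\begin{proof}
Put $\kappa=r^2/\sigma^2$. The set $\Omega$ is finite, and the function
\[
\Psi(f)=\log\sum_{u\in\Omega}\exp(2\kappa\langle u,f\rangle)-\kappa\|f\|^2
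\]
attains its maximum on $\cl A$ at some point $c$. Choose $u\in\Omega$ with
probability proportional to $\exp(2\kappa\langle u,c\rangle)$. The gradient
of $\Psi$ vanishes at $c$, which says that $c=\bb Eu$. The inequality
$\Psi(c+f/2\kappa)\le\Psi(c)$ is exactly \eqref{subg}. Moreover
$\|c\|\le r$, so each value of $u$ has probability at most
$\exp(4\kappa r^2)/|\Omega|\le1/2$.

Let $z$ and $\rho$ be as in Lemma \ref{round}. Since $c(y_0)\ge1$ we have
$z\ne0$. Put $m(u)=\min\{\|z\|,\|u-z\|\}^2$. Then $\bb Em\ge1/2$, because
$m(u)\ge1$ whenever $u\ne z$. Also $\|z\|$ and $\|u-z\|$ are at most $3r$,
so
\[
\bb Em\ge\|z\|^2\,\bb E\|u-z\|^2/9r^2\ge\|z\|^2\rho^2/9r^2 .
\]
Taking the geometric mean of these bounds gives $\bb Em\ge\|z\|\rho/5r$.
Hence
\[
\bb E\bigl(\|z\|^2+\|u-z\|^2-\|u\|^2\bigr)=2\langle z,z-c\rangle
\le20\sigma\|z\|\rho/r\le100\sigma\,\bb Em .
\]
Both integrands vanish at $u=z$. So there is $u\ne z$ in $\Omega$ for which,
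writing $a\ge b$ for the norms of $z$ and $z'=u-z$, we have
$\|u\|^2\ge a^2+b^2/q$. By Bernoulli's inequality,
\[
\|u\|^{2q}\ge a^{2q}\Bigl(1+\frac{b^2}{qa^2}\Bigr)^q
\ge a^{2q}\Bigl(1+\frac{b^2}{a^2}\Bigr)\ge a^{2q}+b^{2q}.\qedhere
\]
\end{proof}

Let $D(\gamma)=4\exp\bigl(4\cdot10^6(3\gamma)^4\log^2(3\gamma)\bigr)$.

\begin{prop}\label{rows}
Let $\gamma,N\ge1$, and let $A$ be an integer matrix with
$\|A\|_m\le\gamma$ and at most $N$ non-zero entries in each row. Then
$A=\sum_{1\le j\le12\gamma^2}A_j$ for integer matrices $A_j$ such that:
\begin{enumerate}
\item[(i)] $\|A_j\|_m^2\le12\gamma^2/j$,
\item[(ii)] each row of $A_j$ has at most $9\gamma^2N$ non-zero entries,
\item[(iii)] for each $y$, the rows of $A_j$ that are non-zero at $y$
comprise at most $D(\gamma)$ distinct functions.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\cl A$ from Lemma \ref{algebra}, and let $r=3\gamma$,
$\sigma=1/(1000\log r)$ and $q=1/(1-100\sigma)$. Then $2(q-1)\log r<1/4$,
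so $r^{2q}\le12\gamma^2$. Call a non-zero $u\in\Lambda$ irreducible if it
cannot be split as in Lemma \ref{split}. Applying that lemma to each sign,
we see that at most $D(\gamma)$ irreducible elements of norm at most $r$ are
non-zero at any given point.

Write each row $u$ of $A$ as a sum $z_1+\dots+z_k$ of non-zero elements of
$\Lambda$ with $\sum_j\|z_j\|^{2q}\le\|u\|^{2q}$ and with $k$ as large as
possible. (For a zero row the sum is empty.) Since $\|z_j\|\ge1$, we have
$k\le12\gamma^2$. By maximality every $z_j$ is irreducible, and clearly
$\|z_j\|\le r$. Order the terms by decreasing norm, so that
$j\|z_j\|^2\le12\gamma^2$, and let the corresponding row of $A_j$ be $z_j$,
or zero if $j>k$. Then (iii) holds. Finally, (i) and (ii) follow from Lemma
\ref{algebra}(i), since the point evaluations on $\cl A$ have norm at most
$1$.
\end{proof}

\begin{theorem}\label{reduce}
Let $A$ be an integer matrix with $\|A\|_m\le\gamma$, where $\gamma\ge1$.
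Then
\[
A=\sum_{i,j\ge1,\ ij\le144\gamma^2}A_{ij},\qquad
\|A_{ij}\|_m\le\frac{12\gamma}{\sqrt{ij}},
\]
where each $A_{ij}$ is an inflation of an integer matrix of degree at most
$\exp(C\gamma^4\log^2(3\gamma))$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{rows} with $N=|Y|$, and delete the repeated rows of
each $A_j$. The resulting matrix has at most $D(\gamma)$ non-zero entries in
each column, and norm at most $\gamma_j=\gamma\sqrt{12/j}\in[1,4\gamma]$.
Apply the proposition to its transpose, with $\gamma_j$ in place of $\gamma$
and $N=D(\gamma)$. We obtain pieces indexed by $i\le144\gamma^2/j$, with the
stated norms. Once its repeated columns are deleted, each piece has at most
$108\gamma^2D(\gamma)$ non-zero entries in each column and at most
$D(4\gamma)$ in each row.
\end{proof}

\section{Matrices of Bounded Degree}

In this section the entries need not be integers. We regard $X$ and $Y$ as
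disjoint, and call the elements of $V=X\cup Y$ vertices. A rectangle
$R=I\times J$ {\bf meets} the vertices in $I\cup J$, and it is
{\bf $S$-small} if $|I|,|J|\le S$. For a function $w$ on $V$ or $t$ on
$X\times Y$, we write $w(I)$ and $t(R)$ for the sums over $I$ and $R$.

The first lemma is a weighted form of an estimate of Bilu and Linial
\cite{bl}.

\begin{lemma}\label{bilu}
Let $w>0$ be a function on $V$, let $0<\eta<1$, and suppose that
\[
|t(I\times J)|\le\min\bigl\{w(I),\,w(J),\,\eta\sqrt{w(I)w(J)}\bigr\}
\]
for all $S$-small rectangles. If $f$ and $g$ are real functions on $X$ and
$Y$, each supported on at most $S$ points, then
\[
\Bigl|\sum_{x,y}t(x,y)f(x)g(y)\Bigr|
\le2\eta\bigl(1+\log(1/\eta)\bigr)\|f\|_{L^2(w)}\|g\|_{L^2(w)} .
\]
\end{lemma}

\begin{proof}
Passing to positive and negative parts costs a factor of $2$, so let $f$ and
$g$ be non-negative unit vectors. With $I_a=\{f>a\}$ and $J_b=\{g>b\}$, the
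sum equals $\int_0^\infty\!\int_0^\infty t(I_a\times J_b)\,da\,db$, and
\[
\int_0^\infty a\,w(I_a)\,da=\int_0^\infty b\,w(J_b)\,db=\tfrac12 .
\]
On the region $b\le\eta a$ we bound the integrand by $w(I_a)$, and obtain at
most $\eta/2$. The region $a\le\eta b$ is symmetric. On the remaining region
we bound it by $\frac\eta2\bigl(\frac ab\,w(I_a)+\frac ba\,w(J_b)\bigr)$,
and obtain at most $\eta\log(1/\eta)$.
\end{proof}

The next proof truncates the powers of a matrix applied to a point mass, a
device familiar from the study of small-set expansion (see \cite{abs}).

\begin{lemma}\label{spectral}
Let $T$ be a real symmetric matrix on a finite set, and suppose that every
column of every power $T^j$, $j\ge0$, has $\ell^1$ norm at most $K$. Let
$0<\tau\le1/2$, and let $n,S$ be positive integers with
$S\ge64K^2\tau^{-4n}$. If $|\langle Tf,g\rangle|\le\tau\|f\|_2\|g\|_2$
whenever $f$ and $g$ are each supported on at most $S$ points, then
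$T=T'+T''$, where $T'$ has operator norm at most $2\tau$ and
$\|T''\|_\infty\le2\cdot4^{-n}$.
\end{lemma}

\begin{proof}
Since its powers are bounded, $T$ is a contraction on $\ell^2$. Fix a basis
vector $e_v$ and put $f_j=T^je_v$. Keeping only the $S$ coordinates of $f_j$
of largest modulus changes it by at most $K/\sqrt S$ in $\ell^2$. Hence
\[
\|f_{j+1}\|_2^2=\langle Tf_j,f_{j+1}\rangle
\le\tau\|f_j\|_2\|f_{j+1}\|_2+2K/\sqrt S,
\]
and so $\|f_{j+1}\|_2^2\le\tau^2\|f_j\|_2^2+4K/\sqrt S$. It follows that
$\|f_n\|_2^2\le\tau^{2n}+8K/\sqrt S\le2\tau^{2n}$.

Let $\Pi$ be the spectral projection of $T$ for the eigenvalues of modulus
greater than $2\tau$. Then
$\|\Pi e_v\|_2^2\le(2\tau)^{-2n}\|f_n\|_2^2\le2\cdot4^{-n}$ for every $v$.
So we may take $T'=T-T\Pi$ and $T''=\Pi T\Pi$.
\end{proof}

\begin{prop}\label{local}
Let $\gamma,D\ge1$ and $0<\eps\le1$, and let $G$ be a matrix of degree at
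most $D$ with $\|G\|_m\le\gamma$. Put
\[
\ell=\log(3\gamma/\eps),\qquad\lambda=2000\gamma\ell,\qquad
k_0=\lceil\log_2(\lambda/\eps)\rceil .
\]
There are an integer $S$ with $\log S\le C\ell^2\log(2D)$ and real numbers
$c_{R,k}$, indexed by the $S$-small rectangles $R$ and the integers
$|k|\le k_0$, such that $\|G-\sum_{R,k}c_{R,k}\chi_R\|_\infty\le\eps$ and
\[
\sum_k\sum_{R\text{ meets }x}2^{-k}|c_{R,k}|\le\lambda,\qquad
\sum_k\sum_{R\text{ meets }y}2^{k}|c_{R,k}|\le\lambda
\]
for all $x\in X$ and $y\in Y$.
\end{prop}

\begin{proof}
Put
\[
\tau=\frac{\eps}{24\gamma},\quad K=\frac{16\gamma D}{\eps},\quad
n=\lceil\log_4(3K)\rceil,\quad S=\lceil64K^2\tau^{-4n}\rceil .
\]
Then $\log S\le C\ell^2\log(2D)$. Call the double sum in the statement that
belongs to a vertex its load. It suffices to show that the function
\[
\Phi(c)=\eps^{-1}\Bigl\|G-\sum c_{R,k}\chi_R\Bigr\|_\infty
+\lambda^{-1}\cdot(\text{largest load})
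\]
has minimum at most $1$; the minimum is attained, since $\Phi(c)\to\infty$
as $c\to\infty$. Write $\langle t,G\rangle=\sum t(x,y)G(x,y)$. Then
$\Phi(c)$ is the maximum of
\[
\frac{\langle t,G\rangle}{\eps}+\sum_{R=I\times J}\sum_k
\Bigl(|c_{R,k}|\,\frac{2^{-k}w_0(I)+2^kw_0(J)}{\lambda}
-c_{R,k}\frac{t(R)}{\eps}\Bigr)
\]
over matrices $t$ with $\sum|t(x,y)|\le1$ and probability measures $w_0$ on
$V$. This expression is convex in $c$ and affine in $(t,w_0)$, and the
latter ranges over a compact convex set. Its infimum over $c$ is $-\infty$
unless
\begin{equation}\label{dual}
|t(I\times J)|\le(\eps/\lambda)\bigl(2^{-k}w_0(I)+2^kw_0(J)\bigr)
\end{equation}
for all $S$-small rectangles and all $|k|\le k_0$, in which case the infimum
is $\langle t,G\rangle/\eps$. By the minimax theorem \cite{sion}, it remains
to prove that \eqref{dual} implies $\langle t,G\rangle\le\eps$.

Extend $t$ to a symmetric matrix on $V$ which vanishes on $X\times X$ and
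$Y\times Y$, and set
\[
w(v)=w_0(v)+\sum_{v'}|t(v,v')|+\frac1{|V|} .
\]
Then $w>0$, $w(V)\le4$ and $|t(I\times J)|\le\min\{w(I),w(J)\}$. For a
non-empty $S$-small rectangle let $\omega=\sqrt{w(I)/w(J)}$. If
$\eps/\lambda\le\omega\le\lambda/\eps$, we use \eqref{dual} with $k$ the
nearest integer to $\log_2\omega$. Otherwise we use the bound
$\min\{w(I),w(J)\}$. In either case
$|t(I\times J)|\le\eta\sqrt{w(I)w(J)}$ with $\eta=3\eps/\lambda$. So Lemma
\ref{bilu} applies, and its constant is at most
\[
\frac{6\eps}{2000\gamma\ell}\,(3+\log2000)\,\ell\le\tau .
\]

For $a\in\bb Z$ let $X_a$ and $Y_a$ consist of the points of $X$ and $Y$ at
which $K^a\le w<K^{a+1}$. If $x\in X_a$, $y\in Y_b$ and $|a-b|\ge2$, then
$|t(x,y)|\le(w(x)+w(y))/K$. Since $G$ has degree at most $D$, all such pairs
together contribute at most $4\gamma D/K=\eps/4$ to $\langle t,G\rangle$.

Now fix $a,b$ with $|a-b|\le1$ and let $W=X_a\cup Y_b$. Restrict $t$ to
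$W\times W$, regard $w$ as a diagonal matrix, and put
$T=w^{-1/2}\,t\,w^{-1/2}$. Then $T^j=w^{-1/2}(tw^{-1})^jw^{1/2}$. The matrix
$tw^{-1}$ is a contraction on $\ell^1(W)$, and $w$ varies on $W$ by a factor
of at most $K^2$, so the columns of $T^j$ have $\ell^1$ norm at most $K$.
Lemma \ref{bilu}, applied to the two off-diagonal corners of $T$, and the
Cauchy--Schwarz inequality give the remaining hypothesis of Lemma
\ref{spectral}. Thus $T=T'+T''$ as in that lemma.

The contribution of $X_a\times Y_b$ to $\langle t,G\rangle$ is
\[
\sum_{x\in X_a,\,y\in Y_b}\sqrt{w(x)w(y)}\;G(x,y)\bigl(T'(x,y)+T''(x,y)\bigr).
\]
Because $\|G\|_m\le\gamma$, the part involving $T'$ is at most
$2\gamma\tau\sqrt{w(X_a)w(Y_b)}\le\gamma\tau\,w(W)$. Because $G$ has degree
at most $D$, the part involving $T''$ is at most $\gamma D4^{-n}w(W)$. The
sum of $w(W)$ over all these pairs $a,b$ is $3w(V)\le12$. Altogether
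\[
\langle t,G\rangle\le\eps/4+12\gamma\tau+12\gamma D4^{-n}\le\eps .\qedhere
\]
\end{proof}

To assemble small rectangles into a few blocky matrices we need two
combinatorial results. The Beck--Fiala theorem \cite{bf} states that if
finitely many real numbers and some sets of their indices are given, with
each index in at most $d$ of the sets, then each number can be rounded up or
down to an integer so that the sum over each set changes by at most $d$. The
Lov\'asz local lemma \cite[Corollary 5.1.2]{as} states that if each of
finitely many events has probability at most $p$ and is independent of a
family consisting of all but at most $d$ of the others, and if
$ep(d+1)\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{sample}
Let $0<\eps\le1$, $\alpha\ge1$ and $\eps\le\beta\le\alpha$. Let
$M=\sum_Rc_R\chi_R$, where the rectangles are $S$-small and $c_R\ge0$.
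Suppose that the sum of $c_R$ over the rectangles meeting a vertex is at
most $\alpha$ for vertices in $X$ and at most $\beta$ for vertices in $Y$.
Then there are $c\in[0,1]$ and blocky matrices $B_1,\dots,B_L$ with
$\|M-c\sum_lB_l\|_\infty\le3\eps$ and
\[
L\le C\alpha\beta\eps^{-2}\log^2(3\alpha/\eps)\log(3S\alpha/\eps).
\]
\end{lemma}

\begin{proof}
Each rectangle contributes to at most $S^2+2S\le3S^2$ entries and vertex
sums. By the Beck--Fiala theorem we can round the $c_R$ to non-negative
integer multiples $c_R'$ of $\eps/3S^2$, changing each entry and each vertex
sum by at most $\eps$. Let $M'=\sum c_R'\chi_R$ and discard the rectangles
with $c'_R=0$. The vertex sums are now at most $2\alpha$ and $2\beta$, so
$M'\le2\beta$, and each vertex is met by at most $\Delta=6\alpha S^2/\eps$
rectangles.

Fix an ordering of the rectangles and put $m=\lceil\log_2(8\alpha/\eps)\rceil$,
so that $m!\ge4\beta/\eps$. We define a random matrix $B$, making all
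choices independently. Keep each $R$ with probability $c_R'/2\alpha$. Each
vertex $v$ picks $j_v$ uniformly from $\{1,\dots,m\}$, and joins the $j_v$-th
kept rectangle that meets it, if there is one. Let $B(x,y)=1$ if $x$ and $y$
join the same rectangle, and $B(x,y)=0$ otherwise. Since a vertex joins at
most one rectangle, $B$ is blocky.

The probabilities of the rectangles meeting a vertex sum to at most $1$. So
the probability that $m$ or more of them, other than a given one, are kept
is at most $1/m!$. Hence, given that a rectangle containing $(x,y)$ is kept,
both $x$ and $y$ join it with probability between $m^{-2}(1-2/m!)$ and
$m^{-2}$. With $b=2\alpha m^2$ it follows that
\[
M'-\eps\le b\,\bb EB\le M'\le2\beta .
\]

Let $B_1,\dots,B_L$ be independent copies of $B$. For each pair $(x,y)$ that
lies in some rectangle, consider the event that $(b/L)\sum_lB_l(x,y)$
differs from its mean by more than $\eps$. (At all other pairs the $B_l$
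and $M'$ vanish.) The variance of $B(x,y)$ is at most $2\beta/b$, so by
Bernstein's inequality this event has probability at most
\[
2\exp\Bigl(-\frac{L(\eps/b)^2}{4\beta/b+2\eps/3b}\Bigr)
\le2\exp\Bigl(-\frac{L\eps^2}{5\beta b}\Bigr).
\]
It is determined by the choices made for $x$, for $y$, and for the
rectangles meeting them. These rectangles meet at most $4S\Delta$ vertices,
and each vertex belongs to at most $S\Delta$ of our pairs. So the local
lemma applies with $d+1\le4S^2\Delta^2$ when
\[
L=\lceil5\beta b\,\eps^{-2}\log(24S^2\Delta^2)\rceil .
\]
Take an outcome in which none of the events occurs, and put $c=b/L\le1$.
\end{proof}

\begin{theorem}\label{sparse}
Let $\gamma,D\ge1$ and $0<\eps\le1$, and let $G$ be a matrix of degree at
most $D$ with $\|G\|_m\le\gamma$. Then there are blocky matrices $B_l$ and
numbers $c_l\in[-1,1]$, $1\le l\le L$, with
$\|G-\sum_lc_lB_l\|_\infty\le\eps$ and
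\[
L\le C\gamma^2\eps^{-2}\log^9(3\gamma/\eps)\log(2D).
\]
\end{theorem}

\begin{proof}
It suffices to obtain an error of $2\eps$. Divide the terms in Proposition
\ref{local} into $N=2(2k_0+1)\le C\ell$ groups, according to $k$ and the sign
of $c_{R,k}$. To each group, transposed or negated if necessary, apply Lemma
\ref{sample} with
\[
\alpha=2^{|k|}\lambda\le2\lambda^2/\eps,\qquad
\beta=2^{-|k|}\lambda\ge\eps/2,
\]
and with $\eps/3N$ in place of $\eps$. The additional errors sum to at most
$\eps$. Since $\alpha\beta=\lambda^2$, each group requires at most
\[
C\lambda^2(\ell/\eps)^2\cdot\ell^2\cdot\ell^2\log(2D)
\le C\gamma^2\eps^{-2}\ell^8\log(2D)
\]
blocky matrices.
\end{proof}

\section{The Discrete Case}

We now combine the two preceding sections. Only boundedly many of the pieces
in Theorem \ref{reduce} have norm comparable to $\gamma$, and the others can
be handled by induction.

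\begin{theorem}\label{discr}
For each $\delta>0$ there is a constant $C_\delta$ with the following
property. Let $\gamma\ge1$ and $0<\eps\le1$, and let $A$ be an integer
matrix, finite or infinite, with $\|A\|_m\le\gamma$. Then there are blocky
matrices $B_l$ and numbers $c_l\in[-1,1]$ such that
\[
\Bigl\|A-\sum_{l=1}^Lc_lB_l\Bigr\|_\infty\le\eps,\qquad
L\le C_\delta\Bigl(\frac{\gamma^3}{\eps}\Bigr)^{2+\delta}.
\]
\end{theorem}

\begin{proof}
First let $A$ be finite. Put $p=2+\delta$, choose $s$ with $1<s<3/2-1/p$,
and let $Z=\sum_{i,j\ge1}(ij)^{-s}$. Since $(3/2-s)p>1$, there is
$Q\ge576$, depending only on $\delta$, such that
\begin{equation}\label{tail}
(12^3Z)^p\sum_{ij>Q}(ij)^{-(3/2-s)p}\le\frac12 .
\end{equation}
We use induction on $\lfloor\log_2\gamma\rfloor$, for all $\eps$ at once.
Decompose $A$ as in Theorem \ref{reduce}, and put
\[
\gamma_{ij}=12\gamma/\sqrt{ij}\ge1,\qquad\eps_{ij}=\eps Z^{-1}(ij)^{-s}.
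\]
As $\sum\eps_{ij}\le\eps$, it suffices to approximate each $A_{ij}$ to within
$\eps_{ij}$.

For $ij\le Q$ we apply Theorem \ref{sparse} to the matrix of bounded degree
of which $A_{ij}$ is an inflation, and inflate the resulting blocky
matrices. The total number used for these pairs is at most a constant,
depending only on $\delta$, times
\[
\gamma^2\eps^{-2}\log^9(3\gamma/\eps)\cdot\gamma^4\log^2(3\gamma).
\]
We fix $C_\delta$ so that this total is at most
$\frac12C_\delta(\gamma^3/\eps)^p$ for all $\gamma$ and $\eps$.

If $\gamma<2$ there are no other pairs, and this starts the induction. In
general, $ij>Q$ implies $\gamma_{ij}\le\gamma/2$. By the inductive hypothesis
and \eqref{tail}, the number of blocky matrices needed for these pairs is at
most
\[
C_\delta\sum_{ij>Q}(\gamma_{ij}^3/\eps_{ij})^p
\le\tfrac12C_\delta(\gamma^3/\eps)^p .
\]
This proves the theorem for finite matrices.

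Now let $X$ and $Y$ be arbitrary, and let $L$ be the integer part of the
bound. Blockiness is a condition on $2\times2$ submatrices, so the blocky
matrices form a compact subset $\cl B$ of $\{0,1\}^{X\times Y}$. For each
finite rectangle, the points of $[-1,1]^L\times\cl B^L$ that give the
required approximation on that rectangle form a closed set, which is
non-empty by the finite case. These sets have the finite intersection
property, and any point common to them will do.
\end{proof}

\section{Arbitrary Masas}

Represent $\cl D$ as the multiplication masa of a standard finite measure
space $(X,\mu)$. We recall the symbol calculus of \cite[Section 3]{kp},
which rests on theorems of Haagerup \cite{haag} and Smith \cite{smith}. Each
w*-continuous $\cl D$-bimodule map $\Phi$ has a symbol
\[
\Gamma(\Phi)(x,y)=\langle f(x),g(y)\rangle,
\]
where $f,g:X\to\ell^2$ are Borel maps which can be chosen so that
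$\sup\|f\|\cdot\sup\|g\|\le\|\Phi\|$. The symbol is determined marginally
almost everywhere (m.a.e.), that is, off a set
$(N\times X)\cup(X\times N)$ with $N$ null, and $\Gamma$ is an injective
unital homomorphism. If $\{I_t\}$ and $\{J_t\}$ are countable families of
disjoint Borel sets, then the characteristic function of
$\bigcup_tI_t\times J_t$ is the symbol of the contractive projection
$T\mapsto\sum_t\chi_{I_t}T\chi_{J_t}$, whose range is a sum of full corners.

\begin{theorem}\label{main}
For each $\delta>0$ there is a constant $C_\delta$ such that the following
hold for every bimodule projection $P$ with $\|P\|\le\gamma$, where
$\gamma\ge1$.
\begin{enumerate}
\item[(i)] For $0<\eps\le1$ there are $L\le C_\delta(\gamma^3/\eps)^{2+\delta}$
contractive bimodule projections $Q_l$ and numbers $c_l\in[-1,1]$ with
\[
\Bigl|\Gamma(P)-\sum_{l=1}^Lc_l\Gamma(Q_l)\Bigr|\le\eps\quad\text{m.a.e.}
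\]
\item[(ii)] $P$ lies in the Boolean algebra generated by
$L\le C_\delta\gamma^{6+\delta}$ contractive bimodule projections
$Q_1,\dots,Q_L$. Thus the range of $P$ is the direct sum of some of the
spaces $\cl N_1\cap\dots\cap\cl N_L$, where each $\cl N_l$ is either the
range or the kernel of $Q_l$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $P\ne0$. After removing a null set from $X$, the symbol
$\phi(x,y)=\langle f(x),g(y)\rangle$ of $P$ takes only the values $0$ and
$1$. Partition $\ell^2$ into countably many Borel sets of diameter less than
$1/\sup\|g\|$, and let $\{X_m\}$ be their non-empty preimages under $f$. If
$x,x'\in X_m$, then $|\phi(x,y)-\phi(x',y)|<1$, and so
$\phi(x,y)=\phi(x',y)$ for all $y$. In the same way $g$ yields a countable
Borel partition $\{Y_n\}$ for the second variable. Hence $\phi$ has a
constant value $A(m,n)$ on $X_m\times Y_n$.

Choosing a point in each of these sets shows that $\|A\|_m\le\gamma$. Apply
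Theorem \ref{discr} to $A$. The function that equals $B_l(m,n)$ on
$X_m\times Y_n$ is the symbol of a contractive projection $Q_l$, and (i)
follows.

For (ii), use (i) with $\eps=1/3$ and with $\delta/3$ in place of $\delta$.
Let $\Sigma$ be the set of $\sigma\in\{0,1\}^L$ with $\sum_lc_l\sigma_l>1/2$.
Then, m.a.e., $\Gamma(P)=1$ exactly where the vector $(\Gamma(Q_l))_l$ lies
in $\Sigma$. Since $\Gamma$ is an injective homomorphism,
\[
P=\sum_{\sigma\in\Sigma}\ \prod_{\sigma_l=1}Q_l
\prod_{\sigma_l=0}(\mathrm{id}-Q_l).
\]
The summands are idempotents with pairwise products zero, and their ranges
are the spaces described.
\end{proof}

The last expression may have exponentially many terms, but it can be
shortened. The length of a Boolean formula is the number of occurrences of
variables in it.

\begin{corollary}
There is an absolute constant $C$ such that every bimodule projection of
norm at most $\gamma$, where $\gamma\ge1$, is given by a Boolean formula of
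length at most $C\gamma^C$ in contractive bimodule projections.
\end{corollary}

\begin{proof}
Use Theorem \ref{main}(i) with $\delta=1$ and $\eps=1/4$, and round each
$c_l$ to the nearest fraction $n_l/4L$, where $n_l\in\bb Z$. The error is now
at most $3/8$, so $\Gamma(P)=1$ exactly where $\sum_ln_l\Gamma(Q_l)>2L$. List
$Q_l$ a total of $n_l$ times if $n_l>0$, and $\mathrm{id}-Q_l$ a total of
$|n_l|$ times if $n_l<0$. The condition says that at least a certain number
of the listed symbols equal $1$. After adding copies of $0$ or $\mathrm{id}$
to the list, it becomes the majority function of $O(L^2)$ symbols. By a
theorem of Valiant \cite{val}, the majority of $n$ variables has a Boolean
formula of length $O(n^{5.3})$.
\end{proof}

\section{Lower Bounds and Exact Sums}

A simple example shows that the growth in Theorem \ref{main}(ii) is at least
quadratic.

\begin{prop}\label{lower}
For each $k\in\bb N$ there is an $\ell^\infty$-bimodule projection on
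$B(\ell^2)$, of norm at most $\sqrt k$, which does not lie in the Boolean
algebra generated by fewer than $k$ contractive bimodule projections.
\end{prop}

\begin{proof}
Index the rows by the countably many $k$-element subsets $x$ of $\bb N$ and
the columns by $y\in\bb N$, and let $A(x,y)=\langle\chi_x,e_y\rangle$. Then
$\|A\|_m\le\sqrt k$. Suppose that each entry of $A$ is a fixed function of
the corresponding entries of blocky matrices $B_1,\dots,B_L$.

Two columns of a blocky matrix are either equal or disjointly supported.
Passing to infinite subsets $L$ times, we find an infinite
$Y\subseteq\bb N$ such that, for each $l$, the columns of $B_l$ indexed by
$Y$ are either all equal or pairwise disjointly supported. Fix a row
$x\subseteq Y$. Each function $B_l(x,\cdot)$ is constant on $Y$ apart from at
most one point, so $A(x,\cdot)$ is constant on $Y$ apart from at most $L$
points. This constant must be $0$, and hence $L\ge k$.
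\end{proof}

\begin{remark}
Theorem \ref{discr} fails, with any finite $L$, for multipliers that are not
integer valued. The kernel $2^{-|x\triangle y|}$ on the finite subsets of
$\bb N$ is positive definite, and so has multiplier norm $1$. If it were
within $1/10$ of a finite combination of blocky matrices, then the set where
$|x\triangle y|=1$ would lie in the Boolean algebra they generate, and would
define a bounded Schur multiplier. This is known to be false
(compare \cite{hhh}): the adjacency matrix of the $n$-cube has trace norm of
order $2^n\sqrt n$, so its multiplier norm is at least a constant times
$\sqrt n$.
\end{remark}

\noindent\textbf{Conjecture.} \emph{Every bimodule projection of norm at
most $\gamma$ lies in the Boolean algebra generated by $\gamma^{2+o(1)}$
contractive ones.}

\medskip

Theorem \ref{sparse} proves this for inflations of matrices of degree
$\exp(\gamma^{o(1)})$. In the general case our additional factor $\gamma^4$
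is, up to logarithmic factors, the logarithm of the degree in Theorem
\ref{reduce}.

Finally, Theorem \ref{main} gives an exact Boolean expression for $P$, but
only an approximate linear one. We do not know whether every bimodule
projection is exactly a signed sum of polynomially many contractive ones.

\end{document}
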